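\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\hs}[1]{\|#1\|_{\rm HS}}
\newcommand{\pn}[1]{[\![#1]\!]}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{On the distance problem for weak Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How far from Euclidean can an $n$-dimensional subspace of a weak Hilbert
space be? Pisier's upper bound is $O(\log n)$, while in spaces with an
unconditional basis the distance stays below every iterate of the logarithm.
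We show that in each weak Hilbert space it is $O((\log\log n)^\alpha)$ for some
$\alpha<1$, and that no exponent $\alpha<1$ serves for all such spaces.
\end{abstract}

\section{Introduction and the main results}

A Banach space $X$ is a {\em weak Hilbert space} if there are $\delta,C>0$
such that every finite-dimensional $E\subset X$ has a subspace of dimension
at least $\delta\dim E$ which is $C$-isomorphic to a Hilbert space and
$C$-complemented in $X$. The class was introduced by Pisier (\cite{P88}, 1988),
following his work with Milman (\cite{MP}, 1986). The definition controls
only a part of $E$, and a basic question is what it implies about the whole of $E$.
Write $d(E)$ for the Banach--Mazur distance from $E$ to the Euclidean space
of the same dimension, and put
$$ d_n(X):=\sup\{d(E): E\subset X,\ \dim E\le n\}. $$

\noindent{\bf The distance problem}\ \ {\sl How fast can $d_n(X)$ grow when
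$X$ is a weak Hilbert space? In particular, must it grow more slowly than
every iterate of the logarithm?}

\medskip
The general estimate is (Pisier \cite{P88}, 1988)
$$ d_n(X)\le C(X)\log n . $$
We know of no published improvement. (We recall an improvement to
$o(\log n)$ being attributed to Maurey, but have no reference for it.)
The standard non-Hilbertian example, the $2$-convexified Tsirelson space, is
very far from this bound: its distances grow more slowly than every iterate of
the logarithm (see Bellenot \cite{Be}, 1984). This turned out to be a general
phenomenon in the presence of a lattice structure (Nielsen and
Tomczak-Jaegermann \cite{NT}, 1992).

\medskip\noindent{\bf The unconditional case}\ \ {\sl If a weak Hilbert space $X$
has an unconditional basis, then $d_n(X)$ is dominated by every iterate of the
logarithm.}

\medskip\noindent
Very slow growth of $d_n(X)$ has structural consequences; for instance, it forces
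all subspaces of $X$ to have the approximation property (Johnson and Szankowski
\cite{JS}, 2012). To our knowledge it has remained open whether the last
statement holds without the basis, and also whether $\log n$ is close to the
truth. Both answers are negative.

\begin{thm}\label{upper}
For every weak Hilbert space $X$ there are $\alpha<1$ and $C$ such that, for
$n\ge16$ and every $E\subset X$ with $\dim E\le n$,\\
{\rm (i)} $d(E)\le C(\log\log n)^\alpha$,\\
{\rm (ii)} there is a projection from $X$ onto $E$ of norm at most
$C(\log\log n)^\alpha$.
\end{thm}

\begin{thm}\label{lower}
For every $\alpha\in(0,1)$ there are a separable weak Hilbert space $X$ and
$c>0$ such that $d_n(X)\ge c(\log\log n)^\alpha$ for all $n\ge16$.
\end{thm}

\noindent{\bf Remarks} (a) Thus $\log\log n$ is the correct scale. A bound
$d_n(X)=O((\log\log n)^\alpha)$ holds for all weak Hilbert spaces if
$\alpha=1$, fails for some of them if $\alpha<1$, and is never attained with
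$\alpha=1$.\\
(b) By the result of \cite{NT}, the spaces of Theorem \ref{lower} do not embed
into any weak Hilbert space with an unconditional basis.

\medskip
Our thinning and blocking steps have analogues in the work of Szarek and Tomczak-Jaegermann on the
nontrivial projection problem (\cite{ST}, 2009). They show that either
discarding a fraction of the directions leaves a Euclidean piece, detected by
Gaussian averages, or there are many long vectors. The long vectors are
thinned out to a well-conditioned family and then regrouped, $k^2$ vectors into
$k$ blocks of $k$, by an argument of James \cite{J64}. We proceed
as follows.

\smallskip\noindent
(1) The distance $d(E)$ is governed by sums of singular values $s_j$ of certain
matrices. Pisier's bound says that each range $t<j\le2t$ contributes $O(1)$.
We thin out the vectors, form $k$ blocks of $k$, and discard directions
{\em twice}, inside the blocks and then among them. This shows that the whole
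range $t<j\le t^2$ contributes $O(1)$, and it is the source of the double
logarithm.\\
(2) Superreflexivity then lowers the exponent below $1$. This step is a
combination of known tools, in the spirit of the Maurey--Pisier construction
of finite-dimensional decompositions in weak Hilbert spaces.

\smallskip\noindent
For Theorem \ref{lower} we place many long vectors in both the ball and its
polar, spread over so many ranges $(t,t^2]$ that no single range detects them.

\section{Notation and preliminaries}

Spaces are real, $|\cdot|$ is the Euclidean norm, $B_2$ is the Euclidean ball,
and $\cK^\circ$ is the polar of a set $\cK$. The singular values of a matrix
$M$ are $s_1(M)\ge s_2(M)\ge\dots$, continued by zeros. We write $\hs{M}$
and $\|M\|_{\rm tr}$ for its Hilbert--Schmidt and trace norms. Recall that
$s_{j+r}(M+R)\le s_j(M)$ if $\rank R\le r$.

For $A:\ell_2^N\to X$ with $Ae_j=x_j$, and a standard Gaussian vector $g$, set
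$$ \rho(A):=\Big(\sum_j\|x_j\|^2\Big)^{1/2},\qquad
   \ell(A):=\big(\E\|Ag\|^2\big)^{1/2}. $$
We have $\ell(AS)\le\ell(A)\|S\|$. If also $B:\ell_2^{N'}\to X^*$ with
$Be_i=y_i$, then $M(A,B)$ denotes the matrix $(y_i(x_j))$. Finally,
$$ \Gamma(X):=\sup\big\{|\det(y_i(x_j))_{i,j\le k}|^{1/k}:
   k\ge1,\ x_j\in B_X,\ y_i\in B_{X^*}\big\}. $$

We use four published results. The first is from \cite{P88}; see also
Chapters 11, 12, 14 and 15 of \cite{P89}. Reflexivity is due to Johnson, and
superreflexivity follows because $\Gamma$ is a local quantity.

\begin{fact}\label{wh}
$X$ is a weak Hilbert space if and only if $\Gamma(X)<\infty$. In that case
$X^*$ is a weak Hilbert space, $X$ is superreflexive, and $X$ has weak type $2$.
The last property means that for some $w$, all $v:X\to\ell_2^k$ and all $r\ge1$,
$$ \inf_{\rank v'<r}\|v-v'\|\le w\,r^{-1/2}\,\ell^*(v),\quad\mbox{where }
   \ell^*(v):=\sup\{\tr(vZ):\ell(Z)\le1\}. $$
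\end{fact}

\begin{fact}[\cite{JP}]\label{uap}
If $X$ is a weak Hilbert space, there is $C$ such that for every
finite-dimensional $E\subset X$ some operator $R$ on $X$ satisfies
$R|_E=Id$, $\|R\|\le C$ and $\rank R\le C\dim E$.
\end{fact}

\begin{fact}[\cite{GG,J72}]\label{gj}
If $Y$ is superreflexive and $\kappa\ge1$, there are $q>1$ and $C$ such that
$\|\sum f_i\|\le C(\sum\|f_i\|^q)^{1/q}$ for every finite basic sequence
$(f_i)$ in $Y$ with basis constant at most $\kappa$.
\end{fact}

\begin{fact}[\cite{BSS}]\label{bss}
For every finite family $(v_j)$ in $\R^r$ there are weights $\omega_j\ge0$,
at most $4r$ of them nonzero, such that
$\sum v_j\otimes v_j\preceq\sum\omega_jv_j\otimes v_j\preceq9\sum v_j\otimes v_j$.
\end{fact}

We also record three standard consequences of the definitions. First,
\begin{equation}\label{weak}
 s_j(M(A,B))\le e\,\Gamma(X)\,\rho(A)\rho(B)/j .
\end{equation}
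Indeed, let $\rho(A)=\rho(B)=1$. By the Cauchy--Binet formula, $s_j^{2j}$ is at
most the sum of the squares of all $j\times j$ minors, and this sum is at most
$\Gamma(X)^{2j}/(j!)^2$.

Second, if $A$ takes values in a finite-dimensional $E\subset X$, then a
Euclidean norm on $E$ exhibits $M(A,B)$ as a product of two Hilbert--Schmidt
operators. Hence
\begin{equation}\label{easy}
 \|M(A,B)\|_{\rm tr}\le d(E)\,\rho(A)\rho(B).
\end{equation}

Third, put
$\Sigma_n:=\sup\{\sum_{j\le n}s_j(M(A,B)):\rho(A),\rho(B)\le1\}$, and let
$\gamma_2$ be the norm of factorization through Hilbert space. If
$\dim E\le n$, then
\begin{equation}\label{proj}
 \mbox{there is a projection $P:X\to E$ with }\gamma_2(P)\le\Sigma_n .
\end{equation}
To see this, norm the operators $v:E\to X$ by the infimum of $\rho(A)\rho(B)$
over all representations $vx=AW(y_i(x))_i$, where $W$ is a contractive matrix
and $y_i=Be_i\in E^*$. By the duality theorem of
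Lindenstrauss--Pe\l czy\'nski and Kwapie\'n (\cite{P86}, Chapter 2), the dual
of this space under the trace pairing consists of the operators $X\to E$
with the norm $\gamma_2$. Suppose that $v(E)\subset E$, and extend the $y_i$ to
$X$ with the same norms. The nonzero eigenvalues of $v$, counted with
multiplicity, are then among those of $WM(A,B)$. So Weyl's inequality gives
$|\tr v|\le\Sigma_n\rho(A)\rho(B)$. A Hahn--Banach extension of the functional
$v\mapsto\tr v$ is the required $P$.

\section{Proof of Theorem \ref{upper}}

Steps (1) and (2) of the Introduction are the following two Propositions.

\begin{prop}\label{window}
For every weak Hilbert space $X$ there is $C_X$ such that, for all $A,B$ and
all integers $t\ge2$,
$$ \sum_{t<j\le t^2}s_j(M(A,B))\le C_X\,\rho(A)\rho(B). $$
\end{prop}

Its proof occupies Section \ref{blocks}.

\begin{prop}\label{gain}
Let $X$ be superreflexive and $\kappa\ge1$. There are $\alpha<1$ and $C$ with
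the following property. If $T_0,T_1,\dots$ are operators on $X$ of norm at most
$\kappa$ and $T_iT_l=T_lT_i=T_i$ for $i<l$, then for all $A$ and $L$
$$ \sum_{i=1}^L\rho\big((T_{i+1}-T_{i-1})A\big)\le CL^\alpha\rho(A). $$
\end{prop}

\noindent{\em Proof.} Put $D_i=T_{i+1}-T_{i-1}$. Identify $A$ with
$(x_j)\in\ell_2(X)$, whose norm is $\rho(A)$, and let operators act
coordinatewise. Choose unit vectors $\phi_i\in\ell_2(X^*)$ with
$\phi_i(D_iA)=\rho(D_iA)$, and set $f_i=D_i^*\phi_i$. Then $\|f_i\|\le2\kappa$.

We have $D_{i'}T_{i+2}=D_{i'}$ for $i'\le i$ and $D_{i'}T_{i+2}=0$ for
$i'\ge i+4$. So, in each residue class of $i$ modulo $4$, the nonzero $f_i$ form
a basic sequence whose partial sum projections are given by the $T_{i+2}^*$.
The space $\ell_2(X^*)$ is superreflexive. Applying Fact \ref{gj} to the four
classes, we get
$\sum_{i\le L}\rho(D_iA)=(\sum_{i\le L}f_i)(A)\le CL^{1/q}\rho(A)$. \qed

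We turn to the Theorem. Since $d(E)$ and $\|P\|$ are both at most
$\gamma_2(P)$, it suffices by (\ref{proj}) to show that
$\Sigma_n\le C(\log\log n)^\alpha$.

There is $\kappa\ge1$ such that, for all finite-dimensional $F\subset X$ and
$G\subset X^*$, some operator $T$ satisfies
$$ T|_F=Id,\quad T^*|_G=Id,\quad\|T\|\le\kappa,\quad
   \rank T\le\kappa(\dim F+\dim G). $$
Indeed, $X$ is reflexive, so Fact \ref{uap} for $X$ and for $X^*$ provides $R$
and $S$ with $R|_F=Id$ and $S^*|_G=Id$. Define $T$ by $I-T=(I-S)(I-R)$.

Fix an integer $t_0\ge4\kappa$ and put $t_{i+1}=t_i^2$. Let $M=M(A,B)$ with
$\rho(A),\rho(B)\le1$. Let $\Pi_i$ be the orthogonal projection onto the first
$t_i$ right singular vectors of $M$ (onto all of them, if there are fewer).
Set $T_0=0$. Inductively, let $T_i$ be the operator above for
$$ F=\mbox{range}(A\Pi_i)+\mbox{range}(T_{i-1}),\qquad
   G=\mbox{range}(T_{i-1}^*). $$
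Then $T_iT_l=T_lT_i=T_i$ for $i<l$. Moreover $\rank T_i\le2\kappa t_i$, by
induction, because $\kappa(t_i+4\kappa t_{i-1})\le2\kappa t_i$.

Let $i\ge1$ and $D_i=T_{i+1}-T_{i-1}$. Since $T_{i+1}A\Pi_{i+1}=A\Pi_{i+1}$,
$$ M\Pi_{i+1}=M(D_iA,B)\,\Pi_{i+1}+M(T_{i-1}A,B)\,\Pi_{i+1}. $$
The last term has rank $r\le2\kappa t_{i-1}\le t_i/2$. For $t_i<j\le t_{i+1}$
we therefore have $j-r>t_{i-1}$ and
$$ s_j(M)=s_j(M\Pi_{i+1})\le s_{j-r}(M(D_iA,B)). $$
Proposition \ref{window}, used for $t=t_{i-1}$ and $t=t_i$, gives
$$ \sum_{t_i<j\le t_{i+1}}s_j(M)\le2C_X\,\rho(D_iA). $$
Choose $L\le C\log\log n$ with $t_{L+1}\ge n$. As $s_1(M)\le1$,
Proposition \ref{gain} yields
$$ \sum_{j\le n}s_j(M)\le t_1+2C_X\sum_{i=1}^L\rho(D_iA)\le C'L^\alpha, $$
with $C'$ and $\alpha<1$ depending only on $X$. This proves
Theorem \ref{upper}.

\section{Proof of Proposition \ref{window}}\label{blocks}

The first lemma is the form of weak type $2$ that we shall use twice.

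\begin{lemma}\label{discard}
Let $X$ have weak type $2$ with constant $w$, let $Z:\ell_2^k\to X$ and let
$0<\ep<1$. There is an orthogonal projection $P$ on $\R^k$ with
$\rank(I-P)\le\ep k$ and $\ell(ZP)\le4w\ep^{-1/2}\rho(Z)$.
\end{lemma}

\noindent{\em Proof.} Assume $Z\ne0$ and put $\delta=\ep/4$. We claim that some
matrix $T$ satisfies
$$ \ell(ZT)\le w\delta^{-1/2}\rho(Z),\qquad\hs{I-T}\le\sqrt{\delta k}. $$
If not, separation of convex sets gives a matrix $W$ such that
\begin{equation}\label{sep}
 \tr W>w\delta^{-1/2}\rho(Z)\,\lambda+\sqrt{\delta k}\,\hs{W},\qquad
 \lambda:=\sup\{\tr(WT):\ell(ZT)\le1\}.
\end{equation}
Extending the functional $ZT\mapsto\tr(WT)$ by the Hahn--Banach theorem, we find
$v:X\to\ell_2^k$ with $W=vZ$ and $\ell^*(v)=\lambda$. Take $v'$ of rank at most
$\delta k$, and let $Q$ be the orthogonal projection onto its range. Then
$(I-Q)v=(I-Q)(v-v')$, so
$$ \tr W=\tr(QW)+\tr((I-Q)vZ)\le
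   \sqrt{\delta k}\,\hs{W}+\|v-v'\|\sqrt k\,\rho(Z). $$
By Fact \ref{wh} with $r=\lfloor\delta k\rfloor+1$, the infimum of $\|v-v'\|$
is at most $w\lambda/\sqrt{\delta k}$. This contradicts (\ref{sep}) and proves
the claim.

At most $4\delta k=\ep k$ singular values of $I-T$ exceed $1/2$. Hence
$|Tx|\ge|x|/2$ on a subspace $F$ of codimension at most $\ep k$. The orthogonal
projection $P$ onto $TF$ has the form $TS$ with $\|S\|\le2$, and so
$\ell(ZP)\le2\ell(ZT)$. \qed

The next lemma is the blocking step. It replaces a Gaussian vector of
coefficients by a vector $\xi$ which is close to it in a prescribed Euclidean
seminorm and for which $A\xi$ is bounded. For $K\succeq0$ we write
$|z|_K^2=\langle Kz,z\rangle$.

\begin{lemma}\label{block}
Let $X$ have weak type $2$ with constant $w$. Let $k\ge2$, $m\le k^2/2$ and
$0<\ep<1$. Let $A:\ell_2^m\to X$ satisfy $\rho(A)\le1$, let $K\succeq0$ be an
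$m\times m$ matrix, and let $F\subset\R^m$ have dimension at most $\ep k$.
There are jointly distributed random vectors $g,\xi$ in $\R^m$ such that $g$ is
standard Gaussian, $\xi\perp F$, and
$$ \big(\E\|A\xi\|^2\big)^{1/2}\le21w^2/\ep,\qquad
   \E|g-\xi|_K^2\le14\sqrt\ep\,\big(\tr K+\sqrt k\,\hs{K}\big). $$
\end{lemma}

\noindent{\em Proof.} Put $\tau=\tr K$. If $\tau=0$, take $\xi=0$. Otherwise
we first flatten the diagonal of $K$. The integers
$n_j=\max\{1,\lceil k^2K_{jj}/2\tau\rceil\}$ add up to at most $k^2$. Choose
disjoint sets $S_j\subset\{1,\dots,k^2\}$ with $|S_j|=n_j$, and define an
isometry $V:\R^m\to\R^{k^2}$ by $Ve_j=n_j^{-1/2}{\bf1}_{S_j}$. Passing from
$A,K,F$ to $AV^*,VKV^*,VF$ preserves $\rho(A)$, $\tau$ and $\hs{K}$. A pair
$(g,\xi)$ for the new data gives the pair $(V^*g,V^*\xi)$ for the old data.
So we may work in $\R^{k^2}$ and assume that all diagonal entries of $K$ are
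at most $2\tau/k^2$.

Partition the coordinates into $k$ blocks of size $k$, and write $A_b$ and
$K_{bb'}$ for the corresponding parts of $A$ and $K$. In a random partition, two
given coordinates share a block with probability at most $1/k$. We can therefore
fix a partition with
\begin{equation}\label{part}
 \sum_b\hs{K_{bb}}^2\le4\tau^2/k^2+\hs{K}^2/k .
\end{equation}

Apply Lemma \ref{discard} to each $A_b$ to get a projection $P_b$, and put
$P=\bigoplus_bP_b$. Let $\gamma=(\gamma_b)$ be a standard Gaussian vector in
$\R^{k^2}$. Define $D:\R^k\to\R^{k^2}$ by letting $De_b$ be $P_b\gamma_b$,
placed in block $b$. Then
$$ \E\rho(AD)^2=\sum_b\ell(A_bP_b)^2\le16w^2/\ep . $$

Now apply Lemma \ref{discard} to $AD$, for each $\gamma$, and intersect the range
of the resulting projection with $\{z:Dz\perp F\}$. We obtain an orthogonal
projection $Q=Q(\gamma)$ on $\R^k$ with
$$ \rank(I-Q)\le2\ep k,\quad\mbox{range}(DQ)\perp F,\quad
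   \ell(ADQ)\le4w\ep^{-1/2}\rho(AD). $$
These are closed conditions on $(\gamma,Q)$, so $Q$ can be chosen measurably.
Let $\eta=(\eta_b)$ be random signs independent of $\gamma$, and set
$$ g=(\eta_b\gamma_b)_b,\qquad\xi=DQ\eta . $$
Then $g$ is standard Gaussian and $\xi\perp F$. Averages over signs are at most
$\sqrt{\pi/2}$ times Gaussian averages, whence
$(\E\|A\xi\|^2)^{1/2}\le16\sqrt{\pi/2}\,w^2/\ep\le21w^2/\ep$.

Since $Pg=D\eta$, we have $g-\xi=(I-P)g+D(I-Q)\eta$. The matrix $I-P$ is block
diagonal and $\hs{I-P}^2\le\ep k^2$. So (\ref{part}) gives
$$ \E|(I-P)g|_K^2=\tr((I-P)K)\le\sqrt\ep\,(2\tau+\sqrt k\,\hs{K}). $$
For the second term,
$$ \E|D(I-Q)\eta|_K^2=\E\tr((I-Q)D^*KD)\le
   \sqrt{2\ep k}\,\big(\E\hs{D^*KD}^2\big)^{1/2}. $$
The $(b,b')$ entry of $D^*KD$ is
$\langle K_{bb'}P_{b'}\gamma_{b'},P_b\gamma_b\rangle$. Its second moment is at
most $\hs{K_{bb'}}^2$ if $b\ne b'$, and at most
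$3(\tr K_{bb})^2\le12\tau^2/k^2$ if $b=b'$. Thus
$\E\hs{D^*KD}^2\le\hs{K}^2+12\tau^2/k$, and the second term is at most
$5\sqrt\ep\,(\tau+\sqrt k\,\hs{K})$. It remains to use
$|z+z'|_K^2\le2|z|_K^2+2|z'|_K^2$. \qed

We can now prove the Proposition. Let $w$ be a weak type $2$ constant for both
$X$ and $X^*$, and put $\beta=e\Gamma(X)$ and $M=M(A,B)$.

We start by thinning out the vectors. Let $\Pi$ be the orthogonal projection
onto the first $t^2$ left singular vectors of $M$. Apply Fact \ref{bss} to the
vectors $(\Pi Me_j,\|x_j\|)$, which lie in a space of dimension at most $t^2+1$.
Replace $x_j$ by $\sqrt{\omega_j}\,x_j$. At most $4t^2+4$ nonzero vectors remain,
and $\rho(A)$ grows by a factor of at most $3$. The new matrix $M'$ satisfies
$\Pi M'M'^*\Pi\succeq\Pi MM^*\Pi$, so $s_j(M')\ge s_j(M)$ for $j\le t^2$.
Do the same with the functionals. At the cost of a factor $9$, and after adding
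zero vectors if necessary, we may thus assume that $M$ is an $m\times m$ matrix
with $m=4t^2+4$, and that $\rho(A),\rho(B)\le1$.

Take $k=4t$ and $\ep=10^{-6}$, so that $m\le k^2/2$ and $\ep k\le t$. It is
enough to bound
$$ \sigma:=\sum_{j>\ep k}s_j(M), $$
and we may assume that $\sigma\ge1000\beta$. Write $M=O|M|$ with $O$ orthogonal.
Let $F$ be the span of the first $\lfloor\ep k\rfloor$ right singular vectors, and
let $K$ be equal to $0$ on $F$ and to $|M|$ on $F^\perp$. Then $\tr K=\sigma$,
and $\hs{K}^2\le2\beta^2/(\ep k)$ by (\ref{weak}). Consequently
$$ 14\sqrt\ep\,(\tr K+\sqrt k\,\hs{K})\le0.014\,\sigma+20\beta\le\sigma/25 . $$

Apply Lemma \ref{block} in $X$ to $(A,K,F)$, obtaining $(g,\xi)$, and in $X^*$ to
$(B,OKO^*,\{0\})$, obtaining $(g',\xi')$. Since $Og$ and $g'$ have the same law,
the two pairs can be realized on one probability space with $g'=Og$. Then
$$ \E|g|_K^2=\sigma,\qquad\E|\xi-g|_K^2\le\sigma/25,\qquad
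   \E|O^*\xi'-g|_K^2\le\sigma/25 . $$
As $\xi\perp F$, we have $M\xi=OK\xi$. By the Cauchy--Schwarz inequality,
$$ \E\langle M\xi,\xi'\rangle=\E\langle K\xi,O^*\xi'\rangle\ge
   \sigma-\tfrac25\sigma-\tfrac1{25}\sigma\ge\sigma/2 . $$
On the other hand, $\langle M\xi,\xi'\rangle=(B\xi')(A\xi)\le\|A\xi\|\,\|B\xi'\|$.
Hence $\sigma\le2(21w^2/\ep)^2$, and Proposition \ref{window} follows.

\section{Optimality, and the proof of Theorem \ref{lower}}

Fix $\theta=(1-\alpha)/2\in(0,1/2)$ and $b=(1-2^{-\theta})^{-1}$. The construction
has three classical ingredients: a dyadic version of a Babenko-type conditional
basis of Hilbert space, random vectors as in Gluskin's spaces, and a
Tsirelson-type restriction on supports.

Put $a_\ell=2^{2^\ell}$, so that $a_{\ell+1}=a_\ell^2$, and let $H_\ell$ be a
Euclidean space of dimension $a_\ell^8=a_{\ell+3}$. We call $\ell$ a {\em level}.
The levels are grouped into the intervals $L_h=\{2^h,\dots,2^{h+1}-1\}$ for
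$h\ge h_0$, where $h_0$ is large enough in terms of $\theta$. Set
$E_h=\bigoplus_{\ell\in L_h}H_\ell$.

\medskip\noindent{\bf A norm on functions of the level.}
For $\phi\in\R^{L_h}$ define
$$ \pn{\phi}:=\min\Big\{\Big(\sum_Iw_I^2\Big)^{1/2}:
   \phi=\sum_Iw_I|I|^{-\theta}{\bf1}_I\Big\}, $$
where $I$ runs over all dyadic subintervals of $L_h$, including the singletons and
$L_h$ itself. This is a Hilbert norm, and for all $\ell$ and $m$,
\begin{equation}\label{prof}
 \pn{\phi}\le|\phi|,\qquad|\phi(\ell)|\le b\pn{\phi},\qquad
 \pn{\phi\,{\bf1}_{[m,\infty)}}\le b\pn{\phi}.
\end{equation}
The first inequality uses the singletons. The second holds because $\ell$ lies in
at most one dyadic interval of each length. For the third, keep the terms with
$I\subset[m,\infty)$ and delete those with $I\cap[m,\infty)=\emptyset$. The other
intervals form a chain $(I_r)$ with $|I_r|=2^r$. Each $I_r\cap[m,\infty)$ is a
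union of maximal dyadic subintervals $I'$ of $L_h\cap[m,\infty)$, and these have
distinct lengths. So the coefficient of an $I'$ of length $2^{r'}$ changes by at
most $\sum_{r>r'}2^{-\theta(r-r')}|w_{I_r}|$. By Young's inequality, the vector
of changes has Euclidean norm at most $(b-1)(\sum w_I^2)^{1/2}$.

\medskip\noindent{\bf The vectors.}
Fix $h$, and put $J=2^h$, $D=\dim E_h$ and $N=16D^2$. Note that
$D\le a_{2J+3}$. Take an index set $\Lambda_h$ of size $N$; the sets $\Lambda_h$
are disjoint for different $h$. Let $S$ be the operator on $E_h$ that equals
$(\dim H_\ell)^{-1}Id$ on each $H_\ell$, so that $\tr S=J$. There are unit
vectors $u_{j\ell},v_{j\ell}\in H_\ell$, for $j\in\Lambda_h$ and $\ell\in L_h$,
such that

\smallskip\noindent
(A) the inner product of any two different members of this family in $H_\ell$ is
at most $a_\ell^{-2}$ in absolute value;\\
(B) $u_j:=\sum_\ell u_{j\ell}$ and $v_j:=\sum_\ell v_{j\ell}$ satisfy
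$\frac1N\sum_ju_j\otimes u_j\succeq S/2$ and
$\frac1N\sum_jv_j\otimes v_j\succeq S/2$.

\smallskip\noindent
Indeed, choose all the vectors independently and uniformly on the spheres.
Property (A) fails with probability at most $4JN^2\exp(-a_J^4/2)$. This is less
than $1/2$ for large $h$, since $\log N=O(4^J)$. The vectors $z_j=S^{-1/2}u_j$
have identity covariance and $|z_j|^2=D$, so
$\E\hs{\frac1N\sum z_j\otimes z_j-I}^2\le D^2/N=1/16$. Hence each half of (B)
fails with probability at most $1/4$.

\medskip\noindent{\bf The space.}
Fix $h_1\ge h_0$ and let $H=\bigoplus_{h_0\le h\le h_1}E_h$. Consider arrays
$c=(c_{j\ell})$, where $j\in\Lambda_h$, $\ell\in L_h$ and $h_0\le h\le h_1$. They
form a Hilbert space under $\pn{c}^2=\sum_j\pn{c_{j\cdot}}^2$. Put
$$ Uc=\sum c_{j\ell}u_{j\ell},\qquad Vc=\sum c_{j\ell}v_{j\ell}. $$
Call $c$ {\em sparse} if, for each $\ell$, at most $a_\ell$ of the entries
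$c_{j\ell}$ are nonzero. For sparse $c$ and $c'$, (A) and (\ref{prof}) give
\begin{equation}\label{rip}
\begin{gathered}
 |Uc|,\ |Vc|\le\sqrt2\,|c|,\\
 |\langle Uc,Vc'\rangle|\le\sum_\ell\frac{|c_{\cdot\ell}|\,|c'_{\cdot\ell}|}{a_\ell}
 \le b^2\pn{c}\,\pn{c'}\sum_{\ell\ge2^{h_0}}\frac1{a_\ell}\le\pn{c}\,\pn{c'},
\end{gathered}
\end{equation}
the last step by the choice of $h_0$. Let $\cK$ and $\cL$ be the images under $U$
and $V$ of the set of sparse arrays with $\pn{c}\le1$. They are compact and
symmetric, and $\cL\subset\cK^\circ$ by (\ref{rip}). Let $X_{h_1}$ be $H$ with
the unit ball
$$ \conv\big(\cK\cup(B_2\cap\cL^\circ)\big). $$
The dual ball is $\cK^\circ\cap\conv(B_2\cup\cL)$, and it contains $\cL$. Each of
its elements is the sum of a point of $\conv\cL$ and a point of $B_2$, and the
latter then lies in $2\cK^\circ$. Therefore
\begin{equation}\label{balls}
 B_{X_{h_1}}\subset(B_2\cap2\cL^\circ)+\conv\cK,\qquad
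 B_{X_{h_1}^*}\subset(B_2\cap2\cK^\circ)+\conv\cL .
\end{equation}

The inclusion $X_{h_1}\to X_{h_1+1}$ and the orthogonal projection in the opposite
direction respect the sets $\cK$, $\cL$ and $B_2$, and hence also
$B_2\cap\cL^\circ$. Both are thus contractions, and the inclusion is isometric.
Let $X$ be the completion of $\bigcup X_{h_1}$.

\medskip\noindent{\bf The distances are large.}
Fix $h$, with $J,N,S$ as above. For $j\in\Lambda_h$ we have
$J^{-\theta}u_j\in\cK$ and $J^{-\theta}v_j\in\cL$. So the operators defined by
$Ae_j=N^{-1/2}J^{-\theta}u_j$ and $Be_j=N^{-1/2}J^{-\theta}v_j$ satisfy
$\rho(A),\rho(B)\le1$. View them as maps into the Euclidean space $E_h$. By (B),
both $AA^*$ and $BB^*$ dominate $S':=\frac12J^{-2\theta}S$. Hence there are
contractions $R,R'$ with $AR=BR'=(S')^{1/2}$. By (\ref{easy}),
$$ d(E_h)\ge\|B^*A\|_{\rm tr}\ge\tr(R'^*B^*AR)=\tr S'=\tfrac12J^\alpha . $$
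Since $\log_2\log_2\dim E_h\le2J+3$, and $J$ runs over all large powers of $2$,
it follows that $d_n(X)\ge c(\log\log n)^\alpha$ for all $n\ge16$.

\medskip\noindent{\bf The space is a weak Hilbert space.}
By Fact \ref{wh} and density, it suffices to bound $\Gamma(X_{h_1})$ independently
of $h_1$. Below, $C\ge1$ denotes constants that depend only on $\theta$. The
determinant is multilinear, so by (\ref{balls}) we need only consider matrices
$G=(\langle x_i,y_{i'}\rangle)_{i,i'\le k}$ with
$$ x_i=x_i^0+Uc^i,\qquad y_i=y_i^0+V\tilde c^{\,i}. $$
Here $x_i^0\in B_2\cap2\cL^\circ$ and $y_i^0\in B_2\cap2\cK^\circ$, and the $2k$
arrays $c^i,\tilde c^{\,i}$ are sparse with $\pn{\cdot}\le1$. The entries of $G$
are at most $6$ in absolute value, so $s_1(G)\le6k$.

Let $m$ be the least integer with $a_m\ge4k$. For each index $j$, let $e(j)$ be
the first level at which one of the $2k$ arrays has a nonzero entry in row $j$,
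with $e(j)=\infty$ if there is none. Consider the Hilbert space
$$ \cP=\{c:\ c_{j\ell}=0\mbox{ whenever }\ell\le\max(e(j),m)\} $$
with the norm $\pn{\cdot}$. {\em Every element of $\cP$ is sparse.} Indeed, for
$\ell>m$ the number of $j$ with $e(j)<\ell$ is at most
$$ 2k\sum_{\ell'<\ell}a_{\ell'}\le4k\,a_{\ell-1}\le a_{\ell-1}^2=a_\ell . $$
So $U$ and $V$ map the unit ball of $\cP$ into $\cK$ and $\cL$, respectively.

Split each $c^i$ into three sparse arrays, according to the position of the entries.

\smallskip\noindent
{\em Low part:} $\ell\le m-5$. Its image under $U$ lies in
$\bigoplus_{\ell\le m-5}H_\ell$, whose dimension is at most
$2a_{m-2}=2\sqrt{a_{m-1}}\le4\sqrt k$.

\smallskip\noindent
{\em Middle part $p_i$:} $m-5<\ell\le\max(e(j),m)$. Entries with $\ell<e(j)$
vanish, so $p_i$ has at most five nonzero entries in each row. By (\ref{prof}),
$\pn{p_i}\le|p_i|\le\sqrt5\,b$.

\smallskip\noindent
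{\em High part $q_i$:} $\ell>\max(e(j),m)$. It belongs to $\cP$, and
$\pn{q_i}\le b$ by (\ref{prof}) applied to each row.

\smallskip\noindent
Split $\tilde c^{\,i}$ in the same way, and put $z_i=x_i^0+Up_i$ and
$\tilde z_i=y_i^0+V\tilde p_i$. Removing the low parts changes $G$ by a matrix of
rank $r\le8\sqrt k$. What is left is the matrix $G'$ with entries
$$ \langle z_i,\tilde z_{i'}\rangle+\langle z_i,V\tilde q_{i'}\rangle
  +\langle Uq_i,\tilde z_{i'}\rangle+\langle Uq_i,V\tilde q_{i'}\rangle . $$
By (\ref{rip}), $|z_i|,|\tilde z_i|\le C$. By (\ref{rip}) and the conditions
$x_i^0\in2\cL^\circ$ and $y_i^0\in2\cK^\circ$, the functionals
$$ q\mapsto\langle z_i,Vq\rangle,\qquad q\mapsto\langle Uq,\tilde z_{i'}\rangle,
   \qquad q\mapsto\langle Uq_i,Vq\rangle $$
have norm at most $C$ on $\cP$. Thus each of the four terms above is the inner
product of two vectors of norm at most $C$ in a Hilbert space ($H$ or $\cP$), one
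depending only on $i$ and the other only on $i'$. It follows that
$\|G'\|_{\rm tr}\le Ck$, and so $s_{r+j}(G)\le s_j(G')\le Ck/j$. Finally,
$$ |\det G|\le(6k)^{8\sqrt k}\prod_{j\le k}\frac{Ck}j\le(6k)^{8\sqrt k}(Ce)^k . $$
The $k$-th root of the right side is bounded uniformly in $k$ and $h_1$. Hence
$\Gamma(X)<\infty$, and Theorem \ref{lower} is proved.

\end{document}
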